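# Hecke operators are t-exact at generic parameters, and torsion vanishing at arbitrary level

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every reductive group over a $p$-adic field, we prove that Hecke operators on $\mathrm{Bun}_G$ attached to tilting modules are perverse t-exact at generic mod $\ell$ parameters. We deduce generic vanishing for all Shimura varieties of abelian type, at all primes $p\neq\ell$, with arbitrary level and arbitrary ramification at $p$. We also prove that the compactly supported cohomology of every local Shimura variety vanishes below the middle degree. The proofs use no case of the classical or categorical local Langlands correspondence.

## 1. Introduction

Let $E/\mathbb Q_p$ be finite, with Weil group $W$ and inertia group $I$. Let $G/E$ be connected reductive, let $\ell\ne p$, and put $\Lambda=\overline{\mathbb F}_\ell$. Write ${}^LG=\hat G\rtimes Q$, where $Q$ is the image of $W$ in $\mathrm{Out}(\hat G)$. After conjugation, a semisimple parameter $\phi:W\to{}^LG(\Lambda)$ factors through a Levi subgroup ${}^LM$ and through no proper parabolic subgroup of ${}^LM$.

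**Definition.** The parameter $\phi$ is *generic* if the cyclotomic character is not a Jordan–Hölder factor of the $W$-module $\hat{\mathfrak g}/\hat{\mathfrak m}$. We use the same definition over $\mathbb C$.

Generic parameters are of weakly Langlands–Shahidi type in the sense of Hamann–Lee [HL, Def. 6.2]. The two notions agree over $\mathbb C$. By Lemma 5.1 they also agree when $\ell\nmid|\phi(I)|$, for example for unramified $\phi$. They agree for all $\phi$ when $\ell$ divides neither $|Q|$ nor the order of the Weyl group.

Put $d_b=\langle2\rho,\nu_b\rangle$. An object $A\in D(\mathrm{Bun}_G,\Lambda)$ lies in ${}^pD^{\le0}$ if $i_b^*A\in D^{\le d_b}$ for all $b\in B(G)$.

**Theorem A.** *Assume $\ell\nmid|\pi_0(Z(G))|$, and let $\phi$ be generic. If $V\in\mathrm{Rep}\,\hat G$ has a good filtration, then $T_V$ is right perverse t-exact on $D^{\rm ULA}(\mathrm{Bun}_G,\Lambda)_\phi$. If $V$ is tilting, then $T_V$ is t-exact there.*

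**Theorem B.** *Let $(\mathbf G,X)$ be a Shimura datum of abelian type and dimension $d$. Let $p\ne\ell$ be any primes, and let $K^p$ be sufficiently small.*

1. *For $i<d$, no irreducible $\mathbf G(\mathbb Q_p)$-subquotient of $H^i(\mathrm{Sh}_{K^p},\Lambda)=\varinjlim_{K_p}H^i(\mathrm{Sh}_{K^pK_p},\Lambda)$ has generic Fargues–Scholze parameter. The same holds for $H^i_c$ when $i>d$. Both statements also hold with complex coefficients.*
2. *Let $K_p$ be hyperspecial, and let $\mathfrak m$ be a maximal ideal of the spherical Hecke algebra with generic parameter. Then $H^i(\mathrm{Sh}_{K^pK_p},\Lambda)_{\mathfrak m}=0$ for $i<d$, and $H^i_c(\mathrm{Sh}_{K^pK_p},\Lambda)_{\mathfrak m}=0$ for $i>d$.*

**Theorem C.** *Let $(G,b,\mu)$ be any local shtuka datum and $K\subset G(E)$ a compact open subgroup. Let $\mathcal S$ be a perverse sheaf in the Satake category supported on $\mathrm{Gr}^{\le\mu}$. Then the geometric cohomology $H^i_c(\mathrm{Sht}(G,b,\mu)_K,\mathcal S)$ vanishes for $i<0$. In particular, a local Shimura variety of dimension $d$ has $H_c^i(-,\Lambda)=0$ for $i<d$.*

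With the above comparison of definitions, Theorem A is the t-exactness assertion of [HL, Conj. 6.4] for torsion coefficients. Theorem B(1) is [HL, Conj. 6.6] in abelian type. Theorem B(2) is [HL, Conj. 1.2] in abelian type, with no restriction on $p$ or $\ell$.

**Earlier results.**

- Caraiani–Scholze [CS1, CS2] and Koshikawa [Ko] treated unitary Shimura varieties at split primes. Hamann–Lee [HL] treated toral parameters for an explicit list of local groups.
- The strongest previous global result is due to Yang–Zhu [YZ]. They prove Theorem B(2), and a parahoric variant, for $p>2$ and $\ell$ larger than the Coxeter number. They use the unipotent categorical correspondence, so their parameters are unramified.
- For general groups, t-exactness on $\mathrm{Bun}_G$ was known only conditionally. See [GHILZ, Thm. 12.6.2] for unramified parameters and [Ca, Prop. 4.1.2] for $\overline{\mathbb Q}_\ell$-coefficients.
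- For local Shimura varieties, Theorem C is the vanishing predicted by the Hansen–Scholze conjecture that these spaces are Stein. That conjecture is known in special cases; see [Y].

We do not treat Shimura varieties outside abelian type, the splitting assertion of [HL, Conj. 6.4], or Theorem A with $\overline{\mathbb Q}_\ell$-coefficients.

**Method.** Over an algebraic curve, Færgeman–Raskin [FR] used Artin vanishing to show that Hecke functors are t-exact modulo objects killed by Whittaker averaging. We follow this idea, and need two new ingredients.

First, Artin vanishing fails for general sheaves on affinoids: the extension by zero of $\Lambda$ from an open disc to a closed disc has $H^2\ne0$. In §§2–3 we prove it for sheaves with overconvergent Verdier dual.

Second, we show in §§4–5 that Whittaker averaging kills nothing at a generic parameter. The averaging kernel behaves like the algebra of functions on a torsor under a shift of the dual of $\hat{\mathfrak g}(-1)$. Averaging over the Weil group contracts this torsor.

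## 2. Artin vanishing for diamonds

Fix a complete algebraically closed field $C\supset E$ with $|C^\times|=\mathbb R_{>0}$. We work over $\mathrm{Spd}\,C$, tilt freely, and use the formalism of [Sc1]. Write $\tilde L$ for the residue field of a valued field $L$. Every complete extension $L$ of $C$ has pro-$p$ inertia group, so $\mathrm{cd}_\ell L=\mathrm{cd}_\ell\tilde L$.

For a point $x$ of a locally spatial diamond, let $C(x)$ be the field of a quasi-pro-étale geometric point at the rank one generization of $x$. Put
$$t(x)=\operatorname{trdeg}(\widetilde{C(x)}/\tilde C).$$
This is additive in fibrations and unchanged by quasi-pro-étale maps.

In this section a *space* is a spatial diamond that is compactifiable and of finite dim.trg over $C$. A *pro-$p$ cover* is a cofiltered limit of finite étale covers in which all maps have $p$-power degree. Pro-$p$ covers are stable under composition. On quasicompact quasiseparated objects, pullback along them is injective on cohomology.

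A *tube* in a space $V$ is a closed subset $Z\subset|V|$ with quasicompact complement that remains closed in the canonical compactification $\overline V$. For $j:V\setminus Z\to V$, put $F_Z=\mathrm{cone}(j_!j^*F\to F)$ and $R\Gamma(Z,F)=R\Gamma(V,F_Z)$.

**Definition 2.1.** A bounded overconvergent complex $F$ on a space $U$ is *tubular* if the following holds. Let $C'/C$ be complete and algebraically closed, let $V\to U_{C'}$ be quasicompact separated étale, and let $Z\subset V$ be a tube. If $\alpha\in H^*(V,F)$ is nonzero on $Z$, then it is nonzero on some quasicompact open subset of $V$ contained in $Z$.

**Lemma 2.2.**

1. *Let a pro-$p$ group $K\subset G(E)$ act on $U$. Suppose that $F$ is bounded and overconvergent and descends to $[U/K]$. Suppose that its Verdier dual there is overconvergent, also after any extension of $C$. Then $F$ is tubular.*
2. *Tubularity is preserved by quasicompact separated étale pullback, by pullback along pro-$p$ covers, and by pushforward along closed immersions.*

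*Proof.* (1) Shrink $K$ so that $V$, $Z$ and $\alpha$ are equivariant, and work on $[V/K]$. The interior $Z^\circ$ consists of the points whose rank one generization lies in $Z$. Since $j$ is quasicompact and $\mathbb DF$ is overconvergent, $Rj_*j^*\mathbb DF$ vanishes on $Z^\circ$ and has the same stalks as $\mathbb DF$ elsewhere. Hence
$$\mathbb D(F_Z)=\varinjlim_h h_!h^*\mathbb DF,$$
where $h$ runs over the inclusions of $K$-stable quasicompact opens of $Z^\circ$.

As $Z$ is closed in $\overline V$, we have $R\Gamma(Z,F)=R\Gamma_c(V,F_Z)$. By duality, $\alpha$ pairs nontrivially with a class in $H^*([V/K],h_!h^*\mathbb DF)$ for some $h$. Cup product with $\alpha$ on this group depends only on $h^*\alpha$. Thus $h^*\alpha\ne0$.

(2) The first assertion is clear. For the second, descend $(V,Z,\alpha)$ to a finite level and use injectivity of pullback. For the third, a quasicompact open of the closed subspace that lies in $Z$ lies in $Z^\circ$. It is therefore contained in a quasicompact open of $Z^\circ$. ∎

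Call a space *$p$-affinoid* if it has a closed immersion into a space with an affinoid perfectoid pro-$p$ cover. This class is stable under products and closed subspaces. It is therefore stable under finite intersections of opens in a separated diamond.

**Theorem 2.3.** *Let $U$ be $p$-affinoid and $F$ tubular, with $F_x\in D^{\le-t(x)}$ for all $x$. Then $R\Gamma(U,F)\in D^{\le0}$.*

*Proof.* By Lemma 2.2 we may assume that $U$ is affinoid perfectoid of characteristic $p$. For an affinoid perfectoid $V=\mathrm{Spa}(R,R^+)$ over $U$, put $V_s=\mathrm{Spec}(R^+/R^{\circ\circ})$. Let $\Psi=R\mathrm{sp}_*F$ be the nearby cycles on $V_s$. We use two standard facts.

(a) Suppose a sheaf on an affine $\tilde C$-scheme has zero stalks at all points of transcendence degree $>j$. Then its cohomology vanishes above degree $j$. Indeed, one may assume that it is finitely generated. Its support then lies in a limit of affine varieties of dimension $\le j$, and Artin's theorem applies.

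(b) For $z\in V_s(\tilde C)$, we have $\Psi_z=\varinjlim R\Gamma(Z,F)$. Here $Z=\{|g_1|,\dots,|g_m|<1\}$, with the $g_i\in R^+$ vanishing at $z$. This is proper base change for admissible blow-ups; it follows from [Hu, §3.5] by passage to the limit. All sufficiently small $Z$ are tubes. Indeed, the intersection of the corresponding closed subsets of $\overline V$ lies in $V$, and $\overline V\setminus V$ is quasicompact.

By (a), it suffices to prove the following for all $k$.

$(P_k)$: For every affinoid $V$ étale over $U$ and every $z\in V_s$ of transcendence degree $k$, we have $\Psi_z\in D^{\le-k}$.

This is vacuous for large $k$. Assume $(P_j)$ for $j>k$. Suppose that $\alpha\in H^a(V,F)$, with $a>-k$, has nonzero germ at a point $z$ of transcendence degree $k$.

*Step 1: the generic fibre.* Lift a transcendence basis at $z$ to a map $V\to B$, where $B$ is the perfectoid closed polydisc of dimension $k$. Let $C_1$ be the completed algebraic closure of the field of the Gauss point of $B$. Let $L\subset C_1$ be the completed maximal unramified extension of that field.

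The germ map at $z$ factors through the cohomology of $V\times_B\mathrm{Spa}\,L$. So $\alpha$ is nonzero there, and hence on the pro-$p$ cover $V_1=V\times_B\mathrm{Spa}\,C_1$.

A rational subset $V'\subset V_1$ is a limit of affinoids étale over $U$. By induction, $\Psi$ lies in degrees $\le-k-j$ at points of $V'_s$ of transcendence degree $j>0$ over $\tilde C_1$. Apply (a) over $\tilde C_1$. It shows that if $\alpha|_{V'}\neq0$, then $\alpha$ has nonzero germ at some point of $V'_s(\tilde C_1)$.

*Step 2: tubes in the generic fibre.* Let $Z=\{|g_i|<1\}\subset V'$ be a tube over $C_1$ with $\alpha|_Z\ne0$. We claim that $\alpha$ is nonzero on $\{|g_i|\le r\}$ for some $r<1$.

Perturb the $g_i$ slightly. Then spread $V'$ and the $g_i$ out to $V'_S\to S$, where $S$ is an affinoid étale neighbourhood of $\mathrm{Spa}\,C_1\to B$. Let $D\subset S_{C_1}$ be a small closed polydisc around the tautological point, with coordinates $u_j$ of norm one.

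The subset $\{|g_i|<1,\ |u_j|<1\}$ of $V'_S\times_SD$ contains $Z$. By the compactness argument in (b), it is a tube once $D$ is small. By tubularity, $\alpha$ is nonzero on $V'_S(|g_i|\le r)\times_SD$ for some $r<1$.

The polydisc $D$ maps to the Gauss point of $B$, and so to a single point of $S$. The residue field of the valued field of that point maps to the reduction of $\mathcal O^+(D)$. The units of this reduction are constant, so the image lies in $\tilde C_1$. By Hensel's lemma, $D\to S$ factors through $\mathrm{Spa}\,L_S$, where $L_S\subset C_1$ is the completed maximal unramified extension of that valued field.

So $\alpha$ is nonzero on $V'_S(|g_i|\le r)\times_S\mathrm{Spa}\,L_S$. The claim follows because $C_1/L_S$ is pro-$p$.

*Step 3: Laurent covers.* Let $\alpha|_{V'}\ne0$ and $f\in\mathcal O(V')$. We claim that $\alpha$ is nonzero on $V'(|f|\le1)$ or on $V'(|f|\ge1)$.

Suppose not. By overconvergence there is a least $r$ such that $\alpha$ is nonzero on $V'(|f|\le r)$, and $r>1$. Apply Step 1, fact (b) and Step 2 to this set, including a rescaling of some $f-c$ among the $g_i$. We find $c\in C_1$ and $1\le r'<r$ such that $\alpha$ is nonzero on $V'(|f-c|\le r')$.

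If $|c|\le r'$, this contradicts the choice of $r$. Otherwise this set lies in $V'(|f|\ge1)$, which is again a contradiction.

*Step 4.* Choose a maximal family of rational subsets of $V_1$ that is stable under intersection and on whose members $\alpha$ is nonzero. By Step 3, for each $f\in\mathcal O(V_1)$ it contains $\{|f|\le1\}$ or $\{|f|\ge1\}$. Its intersection therefore has exactly one rank one point $x$.

Passing to the limit, $\alpha$ gives a nonzero Galois cohomology class of degree $a$ for the field of $x$, with coefficients in $F_x$. That field contains $C_1$, so it has $\mathrm{cd}_\ell\le t(x)-k$. Since $F_x\in D^{\le-t(x)}$, we get $a\le-k$, a contradiction. ∎

## 3. Artin vanishing on $\mathrm{Bun}_G$

Write $\mathrm{Bun}=\mathrm{Bun}_G\times\mathrm{Spd}\,C$. Its category of sheaves does not depend on $C$ [FS, V.2.3]. All its objects are overconvergent, because every $G$-bundle over a geometric point $\mathrm{Spa}(C',C'^+)$ is some $\mathcal E_b$.

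For a dominant coweight $\lambda$, put $d_\lambda=\langle2\rho,\lambda\rangle$ and $e_\lambda=\dim G/P_\lambda$. Let $j_\lambda$ be the inclusion of the Schubert cell $\mathrm{Gr}^\lambda$. Both projections $h_1,h_2:\mathrm{Hck}^\lambda\to\mathrm{Bun}$ of the corresponding Hecke stratum are cohomologically smooth of dimension $d_\lambda$. We map $\mathrm{Gr}^\lambda$ to $\mathrm{Bun}$ by modifying the trivial bundle. These maps are jointly surjective [FS, III.3.1].

**Lemma 3.1.** *The cell $\mathrm{Gr}^\lambda$ is covered by $e_\lambda+1$ opens $\Omega$ with the following property. Each $\Omega$ is an increasing union of quasicompact opens that have the perfectoid closed polydisc $\mathbb B^{d_\lambda}$ as a pro-$p$ cover.*

*Proof.* Cover $G/P_\lambda$ by $e_\lambda+1$ general translates of the big cell, and take their preimages $\Omega$. Each $\Omega$ is an orbit of the positive loop group of a maximal unipotent subgroup. Filtering by root subgroups writes it as a tower of $d_\lambda$ torsors under $\mathbb G_a^\diamondsuit$.

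We induct along this tower. Let $\mathbb B^m\to U$ be a pro-$p$ cover. A $\mathbb G_a^\diamondsuit$-torsor over $U$ has a section over the affinoid perfectoid $\mathbb B^m$. The cocycle of this section is bounded, so all large balls around the section descend to $U$. They exhaust the torsor. Finally, a ball has the pro-$p$ cover $\mathbb B^1$: identify it with a small neighbourhood of $1\in\mathbb G_m$ and extract $p$-power roots. ∎

We call the resulting maps $\mathbb B^{d_\lambda}\to\mathrm{Gr}^\lambda$ *charts*. They lift to the loop group, because the stabilizers in the proof are pro-unipotent.

A positive Banach–Colmez space of dimension $m$ has a quasi-pro-étale cover by an open perfectoid polydisc of dimension $m$ [FS, II.2.5, II.3.1]. Together with Lemma 3.1 and [FS, III.5.1], this gives the following over any complete algebraically closed extension of $C$:
$$\max_{\mathrm{Gr}^\lambda}t=d_\lambda,\qquad\max_{\mathrm{Aut}(\mathcal E_b)}t=d_b.\tag{3.1}$$

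**Lemma 3.2.** *Fix a dominant coweight $\nu$, put $N=d_\nu$, and let $B\in D(\mathrm{Bun})$ be bounded above. Suppose that $R\Gamma(\mathrm{Spa}\,L,B)\in D^{\le N}$ for every finite extension $L$ of the field of a rank one point of a chart of $\mathrm{Gr}^\nu$. Then $i_b^*B\in D^{\le d_b}$ for all $b$ in the image of $\mathrm{Gr}^\nu$.*

*Proof.* Let $Y=\mathrm{Gr}^\nu\times_{\mathrm{Bun},\mathcal E_b}\mathrm{Spd}\,C$. It is a $G(E)$-torsor over an open subset of the space $\mathrm{Gr}^{-w_0\nu}$ of modifications of $\mathcal E_b$. Pull $Y$ back along charts of both cells so that the result $\Sigma$ is nonempty.

The second projection $\Sigma\to\mathbb B^N$ is open. Choose $y\in\Sigma$ over the Gauss point of a small polydisc, whose field has $\mathrm{cd}_\ell=N$. The field of $y$ is a completed algebraic extension of that field, and its degree has finite $\ell$-part. So the field of $y$ also has $\mathrm{cd}_\ell=N$.

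Let $x$ be the first projection of $y$. By (3.1), $t(y)-t(x)\le d_b$. Hence the field of $x$ has $\ell$-cohomological dimension $c\ge N-d_b$ [Se, II.4.2].

Let $\pi=H^a(i_b^*B)$ be the top nonzero cohomology. Choose a pro-$p$ open subgroup $K\subset G_b(E)$ with $\pi^K\ne0$. By restriction to an $\ell$-Sylow subgroup, the field of $x$ has a finite extension $L$ with monodromy in $K$ and with $H^c(L,\Lambda)\neq0$. Over $L$, the trivial representation is a summand of $\pi$. So $H^{a+c}(L,B)=H^c(L,\pi)\ne0$, and $a\le N-c\le d_b$. ∎

For a ULA complex $F$ on the local Hecke stack, put $T_F(A)=Rh_{2*}(h_1^*A\otimes F)$. This functor commutes with colimits.

**Theorem 3.3.** *For $F=Rj_{\lambda*}\Lambda[d_\lambda+e_\lambda]$, the functor $T_F$ is right perverse t-exact.*

*Proof.* Bounded objects generate ${}^pD^{\le0}$, so let $A\in{}^pD^{\le0}$ be bounded. Since $j_{\lambda!}\Lambda$ is ULA, [FS, IV.2.19] identifies $B=T_{Rj_{\lambda*}\Lambda}A$ with $Rh_{2*}h_1^*A$, formed on $\mathrm{Hck}^\lambda$.

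Let $V$ be affinoid and étale over a chart of $\mathrm{Gr}^\nu$. Put $N=d_\nu$ and $n_0=N+d_\lambda+e_\lambda$. By Lemma 3.2 and passage to the limit, it suffices to show that $R\Gamma(V,B)\in D^{\le n_0}$.

Put $Y=\mathrm{Gr}^\nu\times_{\mathrm{Bun},h_2}\mathrm{Hck}^\lambda$. For $K\subset G(E)$ open and pro-$p$, the map $h_1:[Y/K]\to\mathrm{Bun}$ is smooth. So the dual of $h_1^*A$ is, up to an invertible twist, pulled back from $\mathrm{Bun}$. It is therefore overconvergent. By Lemma 2.2, $h_1^*A$ is tubular on every quasicompact open of $Y_V\simeq V\times\mathrm{Gr}^\lambda$.

Let $y\in Y$ satisfy $h_1(y)=b$. By (3.1), it has a lift $y'$ to $Y\times_{h_1,\mathcal E_b}\mathrm{Spd}\,C$ with $t(y')=t(y)+d_b$. This fibre product is pro-étale over a space of two successive modifications of $\mathcal E_b$. So $t(y')\le N+d_\lambda$, and
$$(h_1^*A)_y\in D^{\le N+d_\lambda-t(y)}.$$

By Theorem 2.3, the cohomology of $h_1^*A$ on any $p$-affinoid open of $Y_V$ lies in degrees $\le N+d_\lambda$. By Lemma 3.1, $Y_V$ is exhausted by unions of $e_\lambda+1$ such opens. By Mayer–Vietoris, the cohomology of these unions lies in degrees $\le n_0$.

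It remains to pass to the limit. Write $V$ as a limit of quasicompact stacks $\mathcal V$, étale over some $[\mathrm{Gr}^\nu/K]$, such that $V\to\mathcal V$ is a pro-$p$ cover. By smooth base change,
$$R\Gamma(\mathcal V,B)=R\Gamma(\mathcal Y,h_1^*A),\qquad\mathcal Y=\mathcal V\times_{\rm Bun}\mathrm{Hck}^\lambda.$$
Exhaust $\mathcal Y$ by quasicompact opens $\mathcal Y_r$. Pullback along pro-$p$ covers is injective, so the systems $H^a(\mathcal Y_r,h_1^*A)$ are pro-zero for $a>n_0$. Thus the only possible cohomology above degree $n_0$ is
$$H^{n_0+1}(\mathcal V,B)={\varprojlim}^1M_r,\qquad M_r=H^{n_0}(\mathcal Y_r,h_1^*A).$$

Apply this also to $A^{\oplus\mathbb N}$. We find that $({\varprojlim}^1M_r)^{\oplus\mathbb N}\to{\varprojlim}^1(M_r^{\oplus\mathbb N})$ is bijective. This forces $(M_r)$ to be Mittag-Leffler, by the following argument of Emmanouil [Em].

Otherwise, after passing to a subsequence, choose $m_r\in M_r$ whose image in $M_0$ does not come from $M_{r+1}$. Place $m_r$ in the $r$-th summand. Outside finitely many summands, this sequence is a boundary $(y_r-y_{r+1})_r$. Take a large $j$ outside the support of $y_0$, and sum the $j$-th components over $r\le j$. This gives $m_j=-y_{j+1,j}$ in $M_0$, a contradiction.

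Hence ${\varprojlim}^1M_r=0$. Now take the colimit over $\mathcal V$. ∎

**Proof of Theorem C.** Let $Y$ be the shtuka space at infinite level. Choose a faithful representation of $G$, and let $\mathcal V_1,\mathcal V_b$ be the associated vector bundles. Recording a modification and its inverse embeds $Y$ in
$$\mathcal{BC}\big(\mathcal Hom(\mathcal V_1,\mathcal V_b)(m)\oplus\mathcal Hom(\mathcal V_b,\mathcal V_1)(m)\big)$$
for large $m$. The image is closed. It is cut out by requiring that the two maps are inverse, preserve the tensors defining $G$, and are bounded by $\mu$.

For large $m$ all slopes are at least $1$. By [FS, II.3.1], the ambient space is then a quotient $\mathcal{BC}(\mathcal O(1))^r/E^s$. The images of closed polydisc subgroups exhaust it by $p$-affinoid opens. So $Y$ is exhausted by $p$-affinoid opens $Y'$.

For small $K'$, the quotient $Y'/K'$ is étale over a Schubert variety. Thus $\mathbb D\mathcal S$ is tubular on $Y'$ by Lemma 2.2. By perversity and (3.1), it satisfies the stalk condition of Theorem 2.3. Hence $R\Gamma(Y'/K',\mathbb D\mathcal S)\in D^{\le0}$, and dually $R\Gamma_c(Y'/K',\mathcal S)\in D^{\ge0}$. Take the colimit over $K'$ and $Y'$, and then take derived $K$-invariants. ∎

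## 4. The Whittaker algebra

Let $\mathrm{Sph}$ be the stable monoidal $\infty$-category of ULA complexes with bounded support on the local Hecke stack over $C$. Write $\mathbf 1$ for its unit, and order convolution so that $T_{F\star F'}=T_FT_{F'}$.

The heart of $\mathrm{Sph}$ is $\mathrm{Rep}\,\hat G$, via $V\mapsto S_V$. Convolution is t-exact. Every object is dualizable, since the $S_V$ are. The functor $\mathfrak h(F)=\bigoplus_i{}^pH^i(F)$ is monoidal and takes values in graded representations.

By [FS, VI.6.7] and [AGLR, §6], $\mathrm{Sph}$ is also the constructible equivariant derived category of the Witt vector affine Grassmannian $\mathrm{Gr}$ of the split form of $G$. We use this model in §4.1.

In this section we assume that $G$ is adjoint, and we put $n=\dim G$. For general $G$, each component of $\mathrm{Gr}_G$ is isomorphic to a component of $\mathrm{Gr}_{G_{\rm ad}}$. Pulling back kernels is compatible with convolution, geometric Satake and $W$. So the results below apply to any $G$, with $n=\dim G_{\rm ad}$ and with $\mathcal A$ pulled back to the neutral component.

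### 4.1. Construction and right exactness

Fix a pinning, with maximal unipotent subgroup $U$, and a uniformizer $\varpi$. Let $J$ be the conjugate by $\rho^\vee(\varpi)^{-1}$ of the preimage of $U$ in $L^+G$. Let $\mathcal L$ be the Artin–Schreier sheaf on $J$ given by the sum of the residues of the simple root coordinates. Let $\mathcal W$ be the category of $(J,\mathcal L)$-equivariant constructible complexes on $\mathrm{Gr}$.

The orbits supporting such complexes are the $J\varpi^\nu$ with $\nu$ dominant. They are affine spaces of dimension $m+d_\nu$, where $m=\langle2\rho,\rho^\vee\rangle$. Let $\Delta_\nu$ and $\nabla_\nu$ be the standard and costandard objects. The orbit for $\nu=0$ is minimal, so $\Delta_0=\nabla_0$. Define
$$\Phi:\mathrm{Sph}\to\mathcal W,\qquad\Phi(F)=\Delta_0\star F.$$
Then $\Phi F$ is an iterated extension of the objects $\Delta_\nu\otimes c_\nu(F)$, where
$$c_\nu(F)=(\Phi F)_{\varpi^\nu}[-m-d_\nu]=R\Gamma_c(LU\varpi^\nu,F\otimes\mathcal L^{-1})[d_\nu].$$
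Here $\mathcal L$ is extended to the usual Whittaker sheaf. The second equality holds because $\Phi$ is averaging over $J\cap LU$.

The next result and its proof are those of [BGMRR], transposed to mixed characteristic.

**Proposition 4.1.** *The functor $\Phi$ is t-exact. It sends the Weyl module $\Delta(\lambda)$ to $\Delta_\lambda$ and the dual Weyl module $\nabla(\lambda)$ to $\nabla_\lambda$. Its composite with the realization functor $D^b(\mathrm{Rep}\,\hat G)\to\mathrm{Sph}$ is an equivalence.*

*Proof.* We have $\dim(LU\varpi^\nu\cap\mathrm{Gr}^\lambda)\le(d_\lambda+d_\nu)/2$ [Zh, §2]. This gives right exactness, and duality gives left exactness.

The dimension of $H^0c_\nu(\Delta(\lambda))$ counts the components of dimension $(d_\lambda+d_\nu)/2$ on which $\mathcal L$ is trivial. So it does not depend on the coefficient field. Neither does the Euler characteristic of $c_\nu(\Delta(\lambda))$, because Weyl modules lift to characteristic zero. In characteristic zero, $c_\nu(\Delta(\lambda))=0$ for $\nu\ne\lambda$, by the geometric Casselman–Shalika formula [ILZ].

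The natural map $\Delta_\lambda\to\Phi\Delta(\lambda)$ is therefore surjective, and its source and target have the same class in $K_0$. So it is an isomorphism. The statement for $\nabla(\lambda)$ is dual. Finally, standard and costandard objects each generate both categories, and they have the same Ext groups in both. ∎

The right adjoint $\Phi^R$ is $*$-averaging from $J\cap L^+G$ to $L^+G$, shifted by $[m]$. Put
$$\mathcal A=\Phi^R\Phi(\mathbf 1).$$
This is an algebra in $\mathrm{Sph}$, and $\Phi^R\Phi=\mathcal A\star(-)$ as monads.

By adjunction, $\mathcal A$ lies in perverse degrees $\ge0$. The averaging can be done in two stages. The first is over a smooth affine variety of dimension $m+\operatorname{rk}G$, and the second is over $G/B$. By Artin's theorem, $\mathcal A$ therefore lies in perverse degrees $\le\operatorname{rk}G+2\dim G/B=n$.

**Proposition 4.2.** *If $V$ has a good filtration, then $T_{\mathcal A}T_V[n]$ is right perverse t-exact on $D(\mathrm{Bun}_G,\Lambda)$.*

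*Proof.* We first show that
$$c_\nu(j_{\lambda!}\Lambda[d_\lambda-e_\lambda])\in D^{\ge0}.\tag{4.1}$$
Call a $(J,\mathcal L)$-equivariant complex on $\mathrm{Gr}$, or on the affine flag variety $\mathrm{Fl}$, *positive* if its stalks on each orbit $O$ lie in degrees $\ge-\dim O$. Let $\pi:\mathrm{Fl}\to\mathrm{Gr}$ be the projection. Then $\pi^*\Delta_0$ is positive. Also $\pi_!$ preserves positivity, because an orbit fibre $\mathbb A^j$ contributes only in degree $2j$.

Right convolution with the standard object $\Delta^{\rm Fl}_s$ of a simple affine reflection preserves positivity too. Indeed, its stalk at $y$ is $R\Gamma_c(\mathbb P^1\setminus y,-)[1]$ on the relevant line. This line meets two orbits, of dimensions $k$ and $k+1$, in a point $\infty$ and in $\mathbb A^1$. For $y=\infty$, the set $\mathbb A^1$ contributes degrees $\ge-k$. For $y\ne\infty$, the sets $\{\infty\}$ and $\mathbb G_m$ contribute degrees $\ge-k-1$.

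Let $w$ be the shortest element of the double coset of $\lambda$. It has length $d_\lambda-e_\lambda$. We have shown that
$$\pi_!(\pi^*\Delta_0\star\Delta^{\rm Fl}_w)=\Phi(j_{\lambda!}\mathcal H[d_\lambda-e_\lambda])$$
is positive. Here $\mathcal H$ has constant cohomology sheaves $H^*(P_\lambda/B)$. These lie in degrees $\ge0$, with $H^0=\Lambda$. So $c_\nu(j_{\lambda!}\mathcal H)$ and $c_\nu(j_{\lambda!}\Lambda)$ have the same lowest degree. This proves (4.1).

The sheaf $\Phi S_V$ has a costandard filtration. By (4.1) and adjunction,
$$R\mathrm{Hom}(j_{\lambda!}\Lambda[d_\lambda-e_\lambda],\mathcal A\star S_V)\in D^{\le0}.$$
View $\mathcal N=j_\lambda^!(\mathcal A\star S_V)$ as a complex on $BL_\lambda$, where $L_\lambda$ is the Levi quotient of $P_\lambda$. The last bound says that $R\Gamma(BL_\lambda,\mathcal N)\in D^{\le e_\lambda-d_\lambda}$.

The stalk of $\mathcal N$ is $R\Gamma(BL_\lambda,\mathcal N\otimes Rf_*\Lambda)$, where $f:\mathrm{pt}\to BL_\lambda$. The complex $Rf_*\Lambda$ has constant cohomology sheaves in degrees $\le\dim L_\lambda=n-2e_\lambda$. Thus $\mathcal N[n]\in D^{\le-d_\lambda-e_\lambda}$.

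So $\mathcal A\star S_V[n]$ is an iterated extension of objects $Rj_{\lambda*}\Lambda[d_\lambda+e_\lambda+k]$ with $k\ge0$. Apply Theorem 3.3. ∎

### 4.2. The perverse cohomology of $\mathcal A$

Let $\mathcal R$ be the ind-perverse sheaf attached to $\mathcal O(\hat G)$. Put
$$\mathfrak e=\mathrm{Ext}^2_{\rm Sph}(\mathbf 1,\mathcal R).$$
This is a $\hat G\rtimes W$-module. Since $\mathcal O(\hat G)$ is injective, $\mathrm{Ext}^1(\mathbf 1,\mathcal R)=0$.

There is a canonical isomorphism $S_V\star\mathcal R\simeq V\otimes\mathcal R$. So a map $x:S_V\to S_{V'}[2]$ has a *symbol* $V\to V'\otimes\mathfrak e$, obtained by applying $\mathrm{Hom}(\mathbf 1,-)$ to $x\star\mathcal R$.

Apply this to the connecting maps ${}^pH^i(F)\to{}^pH^{i-1}(F)[2]$. For each $\xi\in\mathfrak e^*$ we get a natural operator $\iota_\xi$ of degree $-1$ on $\mathfrak h(F)$. These operators vanish if $F$ comes from $D^b(\mathrm{Rep}\,\hat G)$, again by injectivity of $\mathcal O(\hat G)$.

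**Lemma 4.3.** *On $\mathfrak h(F\star F')=\mathfrak h(F)\otimes\mathfrak h(F')$, the operator $\iota_\xi$ satisfies the graded Leibniz rule.*

*Proof.* The connecting maps satisfy this rule. By construction, the symbol of $x\star1$ is the symbol of $x$ tensored with the identity. It remains to show that the commutativity constraint identifies $x\star1_{S_{V''}}$ with $1_{S_{V''}}\star x$.

Work over $\mathrm{Spd}\,C\times\mathrm{Div}^1$, with $x$ at the fixed leg and $S_{V''}$ at the moving leg. Let $i$ be the inclusion of the point where the legs meet. The two orders of convolution give two maps $\mathcal S\to\mathcal S'[2]$ between the fusion products [FS, VI.9]. They agree away from $i$, and they restrict on $i$ to the two maps in question.

Their difference factors through $i_*i^!\mathcal S'[2]$. As $\mathcal S'$ is ULA, the map $i^!\mathcal S'\to i^*\mathcal S'$ is obtained by tensoring with $i^!\Lambda\to\Lambda$. This is a map $\Lambda[-2]\to\Lambda$ on $\mathrm{Spd}\,C$, so it is zero. ∎

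**Lemma 4.4.** *There is a $\hat G\rtimes W$-stable lattice $\mathfrak L\subset\hat{\mathfrak g}_{\mathbb Q_\ell}(-1)$ with an equivariant injection $\mathfrak L\otimes\Lambda\to\mathfrak e$.*

*Proof.* Let $\mathfrak e_{\mathbb Z_\ell}$ be the analogue of $\mathfrak e$ with $\mathbb Z_\ell$-coefficients. Because $\mathrm{Ext}^1(\mathbf 1,\mathcal R)$ vanishes mod $\ell$, it is torsion-free. Its reduction mod $\ell$ injects into $\mathfrak e$.

Let $c$ be the first Chern class of the ample determinant line bundle of the adjoint representation [BS]. It is $W$-invariant and additive under convolution. So it acts on the rational fibre functor by an element $e\in\hat{\mathfrak g}$. By ampleness, $e$ is nonzero in each simple factor.

With $\mathbb Q_\ell$-coefficients, use the Casimir element and the bracket to form
$$\mathbf 1\to S_{\hat{\mathfrak g}}\star S_{\hat{\mathfrak g}}\xrightarrow{c\star1}S_{\hat{\mathfrak g}}\star S_{\hat{\mathfrak g}}[2](1)\to S_{\hat{\mathfrak g}}[2](1).$$
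On total cohomology this sends $1$ to $e$. Composing with matrix coefficients gives an equivariant map $\hat{\mathfrak g}^*(-1)\to\mathfrak e_{\mathbb Z_\ell}\otimes\mathbb Q_\ell$.

Total cohomology maps $\mathfrak e_{\mathbb Z_\ell}$ to the free $\mathbb Z_\ell$-module $\mathcal O(\hat G_{\mathbb Z_\ell})$. The composite sends $\xi\in\hat{\mathfrak g}^*$ to the function $g\mapsto\xi(\mathrm{Ad}_ge)$, so it is injective. Therefore the preimage $\mathfrak L$ of $\mathfrak e_{\mathbb Z_\ell}$ is a lattice, and it is saturated in $\mathfrak e_{\mathbb Z_\ell}$. Finally, identify $\hat{\mathfrak g}^*$ with $\hat{\mathfrak g}$ by the Killing form. ∎

**Proposition 4.5.** *We have $\mathfrak e=\mathfrak L\otimes\Lambda$. The algebra $H=\mathfrak h(\mathcal A)$ is $\bigwedge^\bullet\mathfrak e$, and $\iota_\xi$ acts on it by contraction.*

*Proof.* By Proposition 4.1, $\mathrm{Ext}^*(\mathbf 1,\mathcal A\star\mathcal R)=H^*(\hat G,\mathcal O(\hat G))=\Lambda$. The perverse spectral sequence shows that $H^0=\Lambda$, and that the symbol $H^1\to\mathfrak e$ is bijective.

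By Lemma 4.4, we can choose independent $x_1,\dots,x_n\in H^1$. By Lemma 4.3, there are odd derivations $\iota_i$ with $\iota_ix_j=\delta_{ij}$. If $y$ is homogeneous and killed by all $\iota_i$, then
$$y=\iota_n\cdots\iota_1(x_1\cdots x_ny).$$
Since $H$ vanishes above degree $n$, this forces $y\in H^0$.

Applying this to $x_i^2$ and to $x_ix_j+x_jx_i$ shows that they vanish. Taking $y=1$ shows that $x_1\cdots x_n\neq0$. So the $x_i$ generate an exterior algebra $H'\subset H$.

Suppose that $x_iy=0$ for all $i$. Then $y=x_i\iota_iy$, and $\iota_iy$ is killed by $x_j$ for $j\ne i$. Inductively, $y\in x_1\cdots x_nH\subset H'$. Thus $H$ is an essential extension of the $H'$-module $H'$. As $H'$ is self-injective, $H=H'$. ∎

In particular ${}^pH^n(\mathcal A)\simeq\mathbf 1$. Let $\epsilon:\mathcal A\to\mathbf 1[-n]$ be the projection.

**Proposition 4.6.**

1. *The map $1\star\epsilon:\mathcal A\star\mathcal A\to\mathcal A[-n]$ has a section.*
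2. *For $w\in W$ there is an isomorphism $w^*\mathcal A\simeq\mathcal A$ inducing the action of $w$ on $\bigwedge^\bullet\mathfrak e$.*
3. *There is a map $\theta:\mathcal A\to\mathcal A\star\mathcal A\star\mathcal A$ inducing the algebra homomorphism*
$$x\mapsto x\otimes1\otimes1-1\otimes x\otimes1+1\otimes1\otimes x\qquad(x\in\mathfrak e).$$

*Proof.* (1) The pairing $\epsilon\circ\mathrm{mult}$ is perfect, as can be checked on $\mathfrak h$. Its coevaluation $\gamma:\mathbf 1[-n]\to\mathcal A\star\mathcal A$ satisfies $(1\star\epsilon)\gamma=\mathrm{unit}$. So $(\mathrm{mult}\star1)(1\star\gamma)$ is a section.

(2) In the Witt vector model, $w$ acts by a power of Frobenius composed with an automorphism of the split group. Inner automorphisms act trivially on the Hecke stack. The pair $(J,\mathcal L)$ is invariant under Frobenius and under pinned automorphisms. Hence $w^*\mathcal A\simeq\mathcal A$.

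Normalize this isomorphism to be the identity on $H^0$. The induced map on $H$ intertwines $\iota_\xi$ with $\iota_{w\xi}$. By induction on the degree, it is $\bigwedge^\bullet w$.

(3) By Proposition 4.1, there is an object $P$ coming from $D^b(\mathrm{Rep}\,\hat G)$ with $\Phi P\simeq\Phi\mathcal A$. Applying $\Phi^R$ gives an isomorphism of left $\mathcal A$-modules $\mathcal A\star P\simeq\mathcal A\star\mathcal A$. Let $\beta:P\to\mathcal A\star\mathcal A$ be its restriction along the unit.

All $\iota_\xi$ vanish on $\mathfrak h(P)$. So $\beta$ injects $\mathfrak h(P)$ into their common kernel in $H\otimes H$. This kernel is the exterior algebra $H''$ on the elements $1\otimes x-x\otimes1$. By dimension, $\mathfrak h(P)\simeq H''$. Define
$$\theta:\mathcal A\xrightarrow{\mathrm{unit}\star1}\mathcal A\star\mathcal A\simeq\mathcal A\star P\xrightarrow{1\star\beta}\mathcal A\star\mathcal A\star\mathcal A.$$
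On $\mathfrak h$ this is the composite of algebra maps $H\to H\otimes H\simeq H\otimes H''\to H^{\otimes3}$. The identity $1\otimes x=x\otimes1+(1\otimes x-x\otimes1)$ gives the stated formula. ∎

The map $\theta$ is the analogue of the operation $t_1-t_2+t_3$ on a torsor, as in Hopf–Galois theory.

## 5. Proof of Theorem A

Let $I'\subset I$ be the kernel of $I\to\mathbb Z_\ell(1)$, and let $\mathrm{Fr}\in W$ be a Frobenius element. Put $A_M=(Z(\hat M)^W)^\circ$. Its centralizer in $\hat G$ is $\hat M$.

**Lemma 5.1.**

1. *The group $T_\phi=(\hat M^{\phi(I')})^\circ$ is a torus.*
2. *Generic parameters are of weakly Langlands–Shahidi type. The converse holds if $\ell\nmid|\phi(I)|$. It also holds if $\ell$ divides neither $|Q|$ nor the order of the Weyl group.*

*Proof.* (1) Suppose not. Inertia acts on $T_\phi$ through a cyclic $\ell$-group. By [St, Thm. 7.2], it stabilizes a Borel subgroup. We are in characteristic $\ell$, so its fixed points in the unipotent radical have positive dimension. Thus the reduced connected group $(T_\phi^{\phi(I)})^\circ$ is not a torus.

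By the same theorem, $\phi(\mathrm{Fr})$ stabilizes a Borel subgroup of this group. Its unipotent radical is nontrivial and is normalized by $\phi(W)$. By the Borel–Tits theorem, $\phi(W)$ normalizes a proper parabolic subgroup of $\hat M$. This contradicts the choice of $M$.

(2) By Tate duality, the weakly Langlands–Shahidi condition says that $\Lambda(1)$ is not a quotient of $\hat{\mathfrak g}/\hat{\mathfrak m}$. This follows from genericity. It is equivalent to genericity when $I$ acts trivially on $\hat{\mathfrak g}^{\phi(I')}$, which is clearly so if $\ell\nmid|\phi(I)|$.

In the other case, let $\tau$ generate an $\ell$-Sylow subgroup of $\phi(I)$. Then $\tau\in\hat G$. It centralizes $T_\phi$, since $N_{\hat G}(T_\phi)/Z_{\hat G}(T_\phi)$ is a subquotient of the Weyl group. Now $T_\phi$ is the centralizer of $A_M$ in the reductive group $(\hat G^{\phi(I')})^\circ$, so it is a maximal torus there. Thus $\tau$ acts on this group through an element of $\ell$-power order in the adjoint torus. Such an element is trivial. ∎

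Now assume $\ell\nmid|\pi_0(Z(G))|$. Let $\mathcal X$ be the connected component containing $\phi$ of the stack of parameters over $\Lambda$. By [FS, X.0.2], $\mathrm{Perf}(\mathcal X)$ acts on $D(\mathrm{Bun}_G,\Lambda)$, extending the Hecke action with its $W$-equivariance. Denote this action by $*$.

By Theorem 3.3, each $T_V$ raises perverse degrees by a bounded amount. The same holds for every perfect complex, since the bundles $V$ generate $\mathrm{Perf}(\mathcal X)$ under cones and retracts [FS, VIII.5.1].

Let $\mathcal K$ be the Koszul complex on a finite set of generators of the maximal ideal $\mathfrak m_\phi\subset\mathcal O(\mathcal X)$.

**Proposition 5.2.** *Let $\phi$ be generic. If $B$ is bounded above for the perverse t-structure and $T_{\mathcal A}B=0$, then $\mathcal K*B=0$.*

*Proof. Step 1: affine combinations of Weil group elements.* The perverse filtration is monoidal. It makes $T_{\mathcal A}$ a filtered functor with graded pieces $(\bigwedge^i\mathfrak e)[-i]*(-)$. Here $\mathfrak e$ is regarded as a vector bundle on $\mathcal X$ with its tautological $W$-action.

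Call $a\in\mathbb Z[W]$ *realizable* if some filtered endomorphism $f_a$ of $T_{\mathcal A}$ induces $\bigwedge^i(a)$ on the $i$-th graded piece for every $i$.

The group $W$ acts trivially on $D(\mathrm{Bun}_G\times\mathrm{Spd}\,\mathbb C_p)=D(\mathrm{Bun}_G)$. So base change gives isomorphisms $T_F\simeq T_{w^*F}$, natural in $F$. By Proposition 4.6(2), every $w\in W$ is realizable.

If $a_1,a_2,a_3$ are realizable, then
$$\mathrm{mult}\circ(f_{a_1}\star f_{a_2}\star f_{a_3})\circ\theta$$
realizes $a_1-a_2+a_3$. Hence every element of augmentation $1$ is realizable.

*Step 2: a finite group of order prime to $\ell$.* Replace $Q$ by a larger finite quotient of $W$, so that $\Lambda(1)$ and $\mathfrak e$ are representations of ${}^LG$. By Artin–Rees, $\mathcal K$ is the pushforward of a bounded coherent complex $\mathcal K'$ on $\mathcal X'=V(\mathfrak m_\phi^N)$ for some $N$.

On $\mathcal X'$, the universal value of $\mathrm{Fr}$ has finite order. Indeed, its characteristic polynomial in a faithful representation is constant modulo nilpotents. Let $\mathrm{Fr}^k$ be its prime-to-$\ell$ part. Then $\langle I',\mathrm{Fr}^k\rangle$ acts through a finite group $\Gamma$ of order prime to $\ell$.

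The scheme $\mathrm{Hom}(\Gamma,{}^LG)$ is a disjoint union of smooth $\hat G$-orbits, and $\mathcal X'$ is connected. Restriction to $\Gamma$ therefore gives a map
$$\mathcal X'\to BL,\qquad L=Z_{\hat G}(\phi(\Gamma)).$$
Here $L$ is smooth and $L^\circ$ is reductive. The bundle $\mathfrak e$, with its $\Gamma$-action, is pulled back from the $L\times\Gamma$-module $\mathfrak e$.

For $\sigma\in\mathrm{Rep}\,L$, let $\mathcal K_\sigma$ be the pushforward of $\mathcal K'\otimes\sigma$. It is perfect, since locally it is a sum of copies of $\mathcal K$. It is exact in $\sigma$.

*Step 3: $L^\circ$ acts trivially on $\mathfrak a=\mathfrak e^\Gamma$.* An irreducible $W$-module with nonzero $I'$-invariants is an unramified character. So an irreducible subquotient of $\hat{\mathfrak g}(-1)$ with nonzero $\Gamma$-invariants is trivial. By genericity and Lemma 5.1,
$$\hat{\mathfrak g}(-1)^\Gamma=\hat{\mathfrak m}(-1)^\Gamma\subset\mathrm{Lie}\,T_\phi.$$

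Let $T_L$ be a maximal torus of $L$ containing $A_M$. It lies in $\hat M$ and is fixed by $\phi(I')$, so $T_L\subset T_\phi$. Hence it acts trivially on $\hat{\mathfrak g}(-1)^\Gamma$.

By Proposition 4.5, the composition factors of the ${}^LG$-module $\mathfrak e$ occur in $\hat{\mathfrak g}(-1)$. Since $T_L\times\Gamma$ is linearly reductive, $T_L$ acts trivially on $\mathfrak a$. The conjugates of $T_L$ generate $L^\circ$, which proves the claim.

*Step 4.* Lift the averaging idempotent of $\mathbb F_\ell[\Gamma]$ to an element $a\in\mathbb Z[W]$ of augmentation $1$. On $\mathcal X'$, the map $\bigwedge^i(a)$ is the projector onto $\bigwedge^i\mathfrak a$.

Take the colimit along $f_a$ of the filtered object $\mathcal K_\sigma*T_{\mathcal A}B$. We get a finite filtration of the zero object, with graded pieces
$$\mathcal K_{\sigma\otimes\wedge^i\mathfrak a}*B[-i],\qquad0\le i\le r=\dim\mathfrak a.$$
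Replace $\sigma$ by $\sigma\otimes(\det\mathfrak a)^{-1}$. Then $\mathcal K_\sigma*B$ is an iterated extension of the objects
$$\mathcal K_{\sigma\otimes(\det\mathfrak a)^{-1}\otimes\wedge^i\mathfrak a}*B\,[r-i+1],\qquad0\le i<r.\tag{5.1}$$

Let $\sigma$ run over the finitely many irreducible representations of $\pi_0(L)$. Suppose that some $\mathcal K_\sigma*B$ is nonzero. Let $s$ be the least integer such that all of them lie in ${}^pD^{\le s}$. By Step 3, the representations in (5.1) factor through $\pi_0(L)$. So the objects (5.1) lie in ${}^pD^{\le s-2}$, contradicting the choice of $s$. Taking $\sigma$ trivial gives $\mathcal K*B=0$. ∎

**Theorem 5.3.** *Let $\phi$ be generic and let $V$ have a good filtration. Then $\mathcal K*T_VA\in{}^pD^{\le0}$ for every $A\in{}^pD^{\le0}$.*

*Proof.* We have $\mathcal K*A\in{}^pD^{\le0}$, and $A'=T_V(\mathcal K*A)$ is bounded above. Suppose that its top perverse cohomology $B={}^pH^a(A')\neq0$ has degree $a>0$.

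By Proposition 4.2, $T_{\mathcal A}A'[n]\in{}^pD^{\le0}$, and $T_{\mathcal A}[n]$ is right t-exact. It follows that $T_{\mathcal A}B[n]\in{}^pD^{\le-1}$. So the map $\epsilon:T_{\mathcal A}B[n]\to B$ is zero. Apply $T_{\mathcal A}$ to this map and use Proposition 4.6(1). We get $T_{\mathcal A}B=0$, and Proposition 5.2 gives $\mathcal K*B=0$.

But $\mathfrak m_\phi$ acts by zero on $\mathcal K$, hence on $A'$ and on $B$. So $B$ is a retract of $\mathcal K*B$, a contradiction. ∎

**Proof of Theorem A.** Let $A\in{}^pD^{\le0}$ be ULA and $\phi$-local. Then $T_VA$ is also ULA and $\phi$-local. For $K$ open and pro-$p$, the complex $(i_b^*T_VA)^K$ is perfect, and $\mathfrak m_\phi$ acts nilpotently on its cohomology. By Nakayama's lemma, applying $\mathcal K$ does not change its top degree. So $T_VA\in{}^pD^{\le0}$ by Theorem 5.3.

The perverse t-structure restricts to $D^{\rm ULA}(\mathrm{Bun}_G,\Lambda)_\phi$ [HL, §4.3]. If $V$ is tilting, the left adjoint $T_{V^*}$ of $T_V$ is right t-exact there. Hence $T_V$ is left t-exact. ∎

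## 6. Proof of Theorem B

Put $G=\mathbf G_{\mathbb Q_p}$. Fargues–Scholze parameters exist for all $\ell\neq p$. They are compatible with contragredients, with parabolic induction, and with restriction along maps that induce an isomorphism of adjoint groups [FS, I.9.6]. Genericity is preserved by the Chevalley involution. It depends only on the image of the parameter in $\hat G_{\rm ad}\rtimes W$.

### 6.1. Hodge type

Let $(\mathbf G,X)$ be of Hodge type, with Hodge–Tate period map $\pi_{\rm HT}:\mathrm{Sh}_{K^p}\to\mathcal F\ell$. The flag variety $\mathcal F\ell$ is a minuscule Schubert cell of dimension $d$.

By [DHKZ, Thm. I], due in this case to Kim, $\pi_{\rm HT}$ is the base change of a map from the Igusa stack to $\mathrm{Bun}_G$. Let $\mathcal F$ be the $!$-pushforward of $\Lambda$ along that map. It is supported on the image of $\mathcal F\ell$, and it pulls back to $R\pi_{\rm HT!}\Lambda$. By [DHKZ, §1.4], there is a minuscule representation $V$ with
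$$R\Gamma_c(\mathrm{Sh}_{K^p},\Lambda)[d]\simeq i_1^*T_V\mathcal F.\tag{6.1}$$

**Proposition 6.1.** *We have $\mathcal F\in{}^pD^{\le0}$.*

*Proof.* As in [CS1], we use that $\pi_{\rm HT}$ is affinoid. Let $j:\mathrm{Sh}_{K^p}\to\mathrm{Sh}^*_{K^p}$ be the minimal compactification. The period map extends to $\mathrm{Sh}^*_{K^p}$. Moreover, $\mathcal F\ell$ is covered by affinoids whose preimages are affinoid and come from affinoids at finite level [Sc2, IV.1.1], [HJ, §5].

Let $L$ be as in Lemma 3.2. Then $\mathrm{Spa}\,L$ is a limit of finite étale covers of rational subsets of one of these affinoids. So $\mathrm{Sh}^*_{K^p}\times_{\mathcal F\ell}\mathrm{Spa}\,L$ is a limit of affinoid rigid spaces of dimension $\le d$.

On each of these, $j_!\Lambda$ is Zariski-constructible. Its cohomology therefore vanishes above degree $d$ [BM, §7]. Thus $R\Gamma(\mathrm{Spa}\,L,\mathcal F)\in D^{\le d}$, and Lemma 3.2 applies. ∎

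Suppose now that $Z(\mathbf G)$ is connected, and let $\phi$ be generic. By Theorem 5.3 and (6.1), $\mathcal K*R\Gamma_c(\mathrm{Sh}_{K^p},\Lambda)\in D^{\le d}$. The complex $R\Gamma_c$ is admissible, so it is the direct sum of its localizations at parameters [HL, App. A]. By Nakayama's lemma, its $\phi$-part lies in $D^{\le d}$. Poincaré duality gives the statement for $H^i$. This proves (1) over $\Lambda$ in this case.

### 6.2. Abelian type

By definition, there is a Hodge type datum $(\mathbf G_1,X_1)$ with an isogeny $\mathbf G_1^{\rm der}\to\mathbf G^{\rm der}$ that identifies the adjoint data.

We may assume that $\mathbf G_1$ has connected centre. To see this, embed it in $\mathrm{GSp}(V_1)$, and let $Z$ be the centre of the algebra it spans. Let $F$ be an imaginary quadratic field. Then $Z\otimes F$ is a product of CM fields acting on $V_1\otimes F$. The torus $T=\{z\in(Z\otimes F)^\times:z\bar z\in\mathbb G_m\}$ contains $Z(\mathbf G_1)$. Replace $\mathbf G_1$ by $\mathbf G_1T\subset\mathrm{GSp}(V_1\otimes F)$, which has centre $T$.

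Call a smooth representation *degenerate* if none of its irreducible subquotients has generic parameter. This class is stable under subquotients, extensions and direct sums. An admissible representation of $G(\mathbb Q_p)$ is a union of subrepresentations of finite length, and these still have finite length over $G^{\rm sc}(\mathbb Q_p)$. So it is degenerate if and only if its restriction to $G^{\rm sc}(\mathbb Q_p)$ is. The same holds for $\mathbf G_1$.

Let $\mathrm{Sh}_1^0$ and $\mathrm{Sh}^0$ be the neutral components at infinite level at all primes. By strong approximation, $G^{\rm sc}(\mathbb Q_p)$ preserves all components. For $i<d$, the group $H^i(\mathrm{Sh}^0_1)$ is a quotient of $H^i(\mathrm{Sh}(\mathbf G_1))$, so it is degenerate.

The map $\mathrm{Sh}_1^0\to\mathrm{Sh}^0$ is a profinite Galois cover [De, 2.7.11]. Its group maps trivially to $\mathbf G^{\rm ad}(\mathbb A_f)$, so it commutes with $G^{\rm sc}(\mathbb Q_p)$. Continuous cochains with values in a degenerate representation form a degenerate representation. By Hochschild–Serre, $H^i(\mathrm{Sh}^0)$ is degenerate for $i<d$. The same holds for every component of $\mathrm{Sh}(\mathbf G)$, by translation.

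A finite length subrepresentation of $H^i(\mathrm{Sh}(\mathbf G))$ embeds in the cohomology of finitely many components. So $H^i(\mathrm{Sh}(\mathbf G))$ is degenerate for $i<d$. Now apply Hochschild–Serre to $\mathrm{Sh}(\mathbf G)\to\mathrm{Sh}_{K^p}$, and then Poincaré duality. This proves (1) over $\Lambda$.

### 6.3. Complex coefficients

Suppose that $\pi$ occurs in $H^i(\mathrm{Sh}_{K^p},\mathbb C)$ with $i<d$, and that its parameter $\phi$ is generic. By [Sc3, Thm. 1.1], $\phi$ does not depend on $\ell$ or on the isomorphism $\mathbb C\simeq\overline{\mathbb Q}_\ell$. Under every such isomorphism $\pi$ is integral, and hence so is $\phi$. So the Frobenius eigenvalues on $\hat{\mathfrak g}^{\phi(I)}$ are algebraic.

None of them equals $p^{\pm1}$, because $\phi$ is generic and $W$ has finite image on $\hat{\mathfrak m}$. So the reduction of $\phi$ is generic for large $\ell$. It is the parameter of the constituents of the reduction of $\pi$ [FS, IX.5.2]. These occur in $H^i(\mathrm{Sh}_{K^p},\Lambda)$, contradicting §6.2. Duality gives the statement for $H^i_c$.

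### 6.4. Hyperspecial level

We argue as in [Ko]. Let $\pi$ be irreducible. The excursion algebra acts on
$$H^*(K_p,\pi)=\mathrm{Ext}^*(\text{c-Ind}_{K_p}^{G(\mathbb Q_p)}\Lambda,\pi)$$
through the spherical Hecke algebra. Evaluating on unramified principal series shows that $\mathfrak m$ pulls back to the maximal ideal of $\phi_{\mathfrak m}$. So $H^*(K_p,\pi)_{\mathfrak m}=0$ unless $\pi$ has parameter $\phi_{\mathfrak m}$. By (1),
$$R\Gamma(K_p,R\Gamma(\mathrm{Sh}_{K^p},\Lambda))_{\mathfrak m}\in D^{\ge d}.$$

Let $Z_0\subset K_p$ be the central subgroup that acts trivially on the tower. There is a spectral sequence with terms $H^a(\mathrm{Sh}_{K^pK_p},\Lambda)_{\mathfrak m}\otimes H^b(Z_0,\Lambda)$ converging to the cohomology of this complex. Its lowest nonzero term survives. So $H^a(\mathrm{Sh}_{K^pK_p},\Lambda)_{\mathfrak m}=0$ for $a<d$. Poincaré duality, applied to the dual maximal ideal, gives the statement for $H^*_c$. ∎
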